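\documentclass[12pt,a4paper]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\CI}{{\mathcal I}}
\newcommand{\CM}{{\mathcal M}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}

\numberwithin{equation}{section}

\begin{document}

\title{Anisotropic $2$-adic forms of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Artin conjectured that a form of degree~$d$ in more than $d^2$~variables
  over~$\Q_p$ has a nontrivial zero. This is true for $d \le 3$ and false for
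  $d = 4$. For $d = 5$, it is known to hold when $p \ge 11$.
  We construct an explicit quintic form in $27$~variables that has no
  nontrivial zero over~$\Q_2$. More generally, for every odd $d \ge 5$ we
  obtain such a form of degree~$d$ in $d^2 + (d-1)/2$ variables.
  It follows that Artin's conjecture holds in degree~$d$ if and only if $d \le 3$.
  This answers a question of Heath-Brown and disproves the version of the
  conjecture for prime degrees.

  The examples are assembled from a form of degree~$d$ in $2d+1$ variables
  that has no primitive zero modulo~$4$.
\end{abstract}

\maketitle

%==========================================================================

\section{Introduction}

A form with rational coefficients can have a nontrivial rational zero only if
it has one over every field~$\Q_p$. It is therefore useful to know how many
variables make this local condition automatic. There are forms of degree~$d$
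in $d^2$~variables over~$\Q_p$ that have only the trivial zero~\cite{Mordell},
and Artin conjectured that $d^2 + 1$ variables always suffice; see the preface
of~\cite{Artin}. The conjecture is trivial for $d = 1$ and classical for $d = 2$
\cite[Ch.~IV]{Serre}. For $d = 3$ it was proved by Dem'yanov~\cite{Demyanov}
(for $p \neq 3$) and by Lewis~\cite{Lewis}. Its analogue over $\F_p((t))$ holds
in all degrees~\cite{Lang}, and Ax and Kochen~\cite{AK} deduced from this that
for given~$d$ it fails for at most finitely many~$p$.

Terjanian~\cite{Terjanian} disproved the conjecture by means of a quartic form
in $18$~variables over~$\Q_2$. Later, counterexamples with almost exponentially
many variables were found for suitable even degrees
\cite{ArkKar, Brownawell, LM}. Heath-Brown asks for which degrees the conjecture
is true \cite[\S 1]{HB}, and whether there is any counterexample of odd degree
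\cite[Question~1]{HBICM}. The case of prime degree is stated as an open
conjecture in~\cite{BK}.

The degrees $5$, $7$ and~$11$ have received special attention. In these degrees,
a $p$-adic minimization of the form leads to a proof of the conjecture when the
residue field is large enough, as was shown by Birch and Lewis~\cite{BL} and by
Laxton and Lewis~\cite{LL}. For the best known bounds in degrees $7$ and~$11$,
see \cite{Wooley} and~\cite{BK}. For quintic forms over~$\Q_p$, the conjecture
was proved for $p \ge 47$ by Leep and Yeomans~\cite{LY}, for $p \ge 17$ by
Heath-Brown~\cite{HB} and for $p \ge 11$ by Dumke~\cite{Dumke}.

The closest earlier result in the negative direction is recent.
Li has found three cubic forms in $28$~variables without a nontrivial common zero
over~$\Q_2$. (We rely on the account given by Dietmann and
Wooley~\cite[\S\S 1 and~6]{DW}.) Substituting three copies of this system, in
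disjoint sets of variables, into a cubic form in nine variables that has only the
trivial zero, one obtains a counterexample of degree~$9$ in $84$~variables.
Substitutions of this kind produce composite degrees, and we know of no earlier
counterexample of degree $5$, $7$ or~$11$.

In this paper we give counterexamples in all odd degrees $d \ge 5$, which
determines the set of degrees in which the conjecture holds.
We begin in Section~\ref{S:even} with even degrees. There Terjanian's argument
applies, and it supplies tools that we need later.
In Section~\ref{S:singular} we reduce the problem for odd degrees to finding
a function $\{0,1\}^{2d} \to \Z/4\Z$ with certain properties. This function is
constructed in Section~\ref{S:mod4}, which is the heart of the paper, and the
proofs are completed in Section~\ref{S:main}. The quintic form is written out in
Section~\ref{S:quintic}. In Section~\ref{S:odd} we comment on the odd primes.
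None of the proofs depends on a machine computation.

We write $v$ for the $2$-adic valuation. A vector $z \in \Z_2^n$ is
\emph{primitive} if at least one of its entries is odd.

\begin{Definition}
  A form over a field is \emph{anisotropic} if it has only the trivial zero over
  that field. A form $F \in \Z[X_1, \ldots, X_n]$ is \emph{anisotropic
  modulo~$2^k$} if $v(F(z)) < k$ for all primitive $z \in \Z_2^n$.
\end{Definition}

A form that is anisotropic modulo some power of~$2$ is clearly anisotropic
over~$\Q_2$. Our main result is the following.

\begin{Theorem} \label{ThmMain}
  Let $d \ge 5$ be odd. There is a form of degree~$d$ in $d^2 + (d-1)/2$
  variables, with integral coefficients, that is anisotropic over~$\Q_2$.
  In particular, there is such a quintic form in $27$~variables.
\end{Theorem}

In degrees $7$ and~$11$, the number of variables is $52$ and~$126$, respectively.
We deduce Theorem~\ref{ThmMain} in Section~\ref{S:main} from the next statement.

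\begin{Theorem} \label{ThmMod4}
  Let $d \ge 5$ be odd. There is a form of degree~$d$ in $2d+1$ variables that is
  anisotropic modulo~$4$.
\end{Theorem}

The proof is given in Section~\ref{S:mod4}. Over $\F_2[t]/(t^2)$ in place
of~$\Z/4\Z$, the Chevalley--Warning theorem provides a primitive zero as soon as
there are more than $2d$~variables. So the construction has to make use of
the carry in $1 + 1 = 2$.

\begin{Corollary} \label{CorDegrees}
  Artin's conjecture holds for forms of degree~$d$ over all the fields~$\Q_p$
  if and only if $d \le 3$. For every $d \ge 4$, it fails over~$\Q_2$.
\end{Corollary}

Bonolis, Browning, Glas and Wang~\cite{BBGW} have recently shown that every cubic
form over~$\Q$ in more than $3^2$~variables has a nontrivial rational zero.
The corresponding statement is false in every larger odd degree.

\begin{Corollary} \label{CorSmooth}
  Let $d \ge 5$ be odd. There is a nonsingular form of degree~$d$ over~$\Q$ in
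  $d^2 + (d-1)/2$ variables that has no nontrivial zero over~$\Q_2$, and hence none
  over~$\Q$.
\end{Corollary}

%==========================================================================

\section{Forms of even degree} \label{S:even}

The ideas in this section are due to Terjanian~\cite{Terjanian}, who used them
for $d = 4$, and we claim no novelty for its results. We state them in the
generality needed below.

Let $R$ be $\F_2$ or~$\Z/4\Z$. Every function $g \colon \{0,1\}^n \to R$ is given
by a unique multilinear polynomial over~$R$ in the coordinate functions
$\xi_1, \ldots, \xi_n$. We write $\deg g$ for the degree of this polynomial; its
constant term is~$g(0)$. Since $\xi_i^2 = \xi_i$, we have
$\deg(g g') \le \deg g + \deg g'$.

If $g$ has values in~$\Z/4\Z$, then $\bar{g}$ denotes its reduction modulo~$2$.
If $\eta$ has values in~$\F_2$, then $2\eta$ is a well-defined function with values
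in~$\Z/4\Z$, of the same degree as~$\eta$, and every~$g$ with $\bar{g} = 0$ is of
this form. Lifting coefficients, we can also write $\eta = \bar{g}$ with
$\deg g = \deg \eta$, and with $g(0) = 0$ if $\eta(0) = 0$.

For $z \in \Z_2^n$, we denote by $[z] \in \{0,1\}^n$ the vector of parities of the
entries of~$z$. So $z$ is primitive if and only if $[z] \neq 0$.

\begin{Lemma} \label{L:mod2}
  Let $m \ge 1$ and let $\eta \colon \{0,1\}^n \to \F_2$ satisfy $\eta(0) = 0$ and
  $\deg \eta \le m$. Then there is a form $H \in \Z[X_1, \ldots, X_n]$ of degree~$m$
  such that $H(z) \equiv \eta([z]) \bmod 2$ for all $z \in \Z_2^n$.
\end{Lemma}

\begin{proof}
  Replace each monomial of~$\eta$ by a monomial of degree~$m$ that involves exactly
  the same variables.
\end{proof}

(Here and below, the zero polynomial counts as a form of any degree.)
When $m$ is even, we can prescribe the values modulo~$4$, at the cost of one degree.

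\begin{Lemma} \label{L:mod4}
  Let $m \ge 2$ be even and let $g \colon \{0,1\}^n \to \Z/4\Z$ satisfy $g(0) = 0$
  and $\deg g \le m - 1$. Then there is a form $G \in \Z[X_1, \ldots, X_n]$ of
  degree~$m$ such that $G(z) \equiv g([z]) \bmod 4$ for all $z \in \Z_2^n$.
\end{Lemma}

\begin{proof}
  Set $j = m - 1$, which is odd, and consider the form
  \[ E(T_1, \ldots, T_j) = j \, T_1 \cdots T_j \, (T_1 + \ldots + T_j) \]
  of degree~$m$. We claim that for $a \in \Z_2^j$,
  \begin{equation} \label{E:indicator}
    E(a) \equiv \begin{cases}
                  1 \bmod 4 & \text{if all $a_i$ are odd,} \\
                  0 \bmod 4 & \text{otherwise.}
                \end{cases}
  \end{equation}
  If at least two of the~$a_i$ are even, then their product is divisible by~$4$.
  If exactly one is even, then both the product and the sum are even, since $j - 1$ is even.
  If all are odd and exactly $k$ of them are congruent to $-1$ modulo~$4$, then
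  $E(a) \equiv (-1)^k j (j - 2k) \bmod 4$. This is congruent to $j^2 \equiv 1$ when
  $k$ is even, and to $-j^2 + 2 \equiv 1$ when $k$ is odd. This proves~\eqref{E:indicator}.

  By linearity, we can assume that $g = \xi_{i_1} \cdots \xi_{i_l}$ with
  $1 \le l \le j$. Then we take $G = E(X_{i_1}, \ldots, X_{i_l}, X_{i_l}, \ldots, X_{i_l})$.
\end{proof}

The passage from forms that are anisotropic modulo~$4$ to counterexamples is standard.

\begin{Lemma} \label{L:stack}
  Let $\Phi$ be a form of degree $d \ge 2$ in $n$~variables that is anisotropic
  modulo~$4$. Then there is a form of degree~$d$ that is anisotropic modulo~$2^d$,
  in $nd/2$ variables if $d$ is even, and in $n(d-1)/2 + d$ variables if $d$ is odd.
\end{Lemma}

\begin{proof}
  Lemma~\ref{L:mod2}, applied to $1 + \prod_{i=1}^d (1 + \xi_i)$, gives a form~$N$ of
  degree~$d$ in $d$~variables that is anisotropic modulo~$2$. Using disjoint blocks of
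  variables $X^{(j)}$ and~$W$, we set
  \[ F = \sum_{j=0}^{\lfloor d/2 \rfloor - 1} 4^j \, \Phi(X^{(j)}) + 2^{d-1} N(W) \,, \]
  where the last term is omitted when $d$ is even.

  We evaluate $F$ at a primitive vector. A nonzero block is a power of~$2$ times a
  primitive vector. So by homogeneity, a nonzero block~$X^{(j)}$ contributes a nonzero
  term whose valuation is congruent to $2j$ or $2j+1$ modulo~$d$, and a nonzero
  block~$W$ contributes a nonzero term whose valuation is congruent to $d - 1$.
  The nonzero terms therefore have pairwise distinct valuations, and the valuation of
  their sum is the smallest of these. At least one block is primitive, and its term has
  valuation less than~$d$.
\end{proof}

\begin{Proposition} \label{P:even}
  Let $d \ge 4$ be even. There is an anisotropic form of degree~$d$ over~$\Q_2$ in
  $3d(d-1)/2 > d^2$ variables.
\end{Proposition}

\begin{proof}
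  Apply Lemma~\ref{L:mod4} with $m = d$ to $g = 1 - \prod_{i=1}^{d-1} (1 - \xi_i)$.
  The resulting form~$G$ in $d-1$ variables is congruent to~$1$ modulo~$4$ on primitive
  vectors and to~$0$ on all other vectors. The sum of three copies of~$G$ in disjoint
  blocks of variables counts the primitive blocks modulo~$4$, so it is anisotropic
  modulo~$4$. Now use Lemma~\ref{L:stack}.
\end{proof}

%==========================================================================

\section{Singular functions} \label{S:singular}

Lemma~\ref{L:mod4} has no analogue in odd degree. If $F$ has odd degree and $F(z)$ is
odd, then $F(-z) = -F(z) \not\equiv F(z) \bmod 4$, although $[-z] = [z]$.
However, for our purpose the residue of~$F(z)$ modulo~$4$ matters only when $F(z)$ is
even. This suggests looking at forms $\sum_i X_i G_i$, with $G_i$ as in
Lemma~\ref{L:mod4}, such that all the~$G_i$ are even whenever the sum is even.

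\begin{Definition} \label{D:singular}
  Let $f \colon \{0,1\}^n \to \F_2$ and $k \ge 1$. We write $Z(f)$ for the zero set
  of~$f$, and $\CI_k(f)$ for the space of all functions $\{0,1\}^n \to \F_2$ of
  degree at most~$k$ that vanish on~$Z(f)$. We set
  \[ \CM_k(f) = \xi_1 \CI_k(f) + \ldots + \xi_n \CI_k(f) \,, \]
  and we say that $f$ is \emph{$k$-singular} if $f \in \CM_k(f)$.
\end{Definition}

The name reflects the fact that all zeros modulo~$2$ of the form constructed in the
next proof are singular. By Hensel's Lemma, this must be so for any anisotropic form.

\begin{Proposition} \label{P:criterion}
  Let $d \ge 3$ be odd. Assume that $P \colon \{0,1\}^n \to \Z/4\Z$ has the following
  properties.
  \begin{enumerate}[\upshape(1)]
    \item \label{I:degree} $\deg P \le d$.
    \item \label{I:zeros} $P(\xi) = 0$ if and only if $\xi = 0$.
    \item \label{I:singular} $\bar{P}$ is $(d-2)$-singular.
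  \end{enumerate}
  Then there is a form of degree~$d$ in $n+1$ variables that is anisotropic modulo~$4$.
\end{Proposition}

\begin{proof}
  Let $f = \bar{P}$ and $Z = Z(f)$; note that $0 \in Z$. By~\eqref{I:singular}, there are
  functions $g_1, \ldots, g_n \colon \{0,1\}^n \to \Z/4\Z$ of degree at most $d - 2$,
  with $g_i(0) = 0$, such that
  \begin{equation} \label{E:decomp}
    f = \sum_{i=1}^n \xi_i \bar{g}_i
    \qquad\text{and}\qquad \bar{g}_i|_Z = 0 \quad\text{for all $i$.}
  \end{equation}
  In particular, $\deg f \le d - 1$. The function $P - \sum_i \xi_i g_i$ has even values
  and degree at most~$d$, and it vanishes at the origin. So there is
  $h \colon \{0,1\}^n \to \F_2$ with $\deg h \le d$ and $h(0) = 0$ such that
  \begin{equation} \label{E:correction}
    P = \sum_{i=1}^n \xi_i g_i + 2h \qquad \text{on $Z$.}
  \end{equation}
  (We can achieve this on all of~$\{0,1\}^n$, but we only need it on~$Z$.)

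  Since $d - 1$ is even, Lemma~\ref{L:mod4} gives forms~$G_i$ of degree $d - 1$ with
  $G_i(z) \equiv g_i([z]) \bmod 4$. Lemma~\ref{L:mod2} gives a form~$C$ of degree $d - 1$
  and a form~$H$ of degree~$d$ with $C(z) \equiv f([z])$ and $H(z) \equiv h([z])$
  modulo~$2$. We define
  \begin{equation} \label{E:Phi}
    \Phi(U, X) = U^d + U \, C(X) + \sum_{i=1}^n X_i \, G_i(X) + 2 H(X) \,.
  \end{equation}
  Let $(u, z) \in \Z_2^{n+1}$ be primitive and set $\xi = [z]$. By~\eqref{E:decomp},
  \[ \Phi(u, z) \equiv u + u f(\xi) + f(\xi) \bmod 2 \,. \]
  So $\Phi(u, z)$ is odd unless $u$ is even and $\xi \in Z$.

  In this remaining case, $\xi \neq 0$ because $(u,z)$ is primitive. Both $u$ and $C(z)$
  are even, so the first two terms of~\eqref{E:Phi} are divisible by~$4$. Each $G_i(z)$
  is even by~\eqref{E:decomp}, which implies that
  $z_i G_i(z) \equiv \xi_i g_i(\xi) \bmod 4$. Using~\eqref{E:correction}, we obtain
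  $\Phi(u, z) \equiv P(\xi) \bmod 4$, and this is nonzero by~\eqref{I:zeros}.
\end{proof}

It is easy to satisfy conditions \eqref{I:degree} and~\eqref{I:zeros} with $n = 2d$; the
difficulty lies in achieving~\eqref{I:singular} as well. The following lemma gives
a supply of singular functions. We split the coordinates as $(s, t, x, y)$, where $s$
and~$t$ are single coordinates, $x = (x_1, \ldots, x_k)$, and $y$ has any length.

\begin{Lemma} \label{L:glue}
  Let $k \ge 3$ and set $\delta = \prod_{i=1}^k (1 + x_i)$, so that $\delta$ is the
  indicator function of $x = 0$. Let $a_1$ and~$a_2$ be $\F_2$-valued functions of~$(x, y)$
  of degree at most~$k$ that vanish when $x = 0$. Assume that
  \[ r = \delta + a_1 + a_2 \]
  has degree at most $k - 1$. Then the function $f(s,t,x,y)$ given by the table
  \[ \renewcommand{\arraystretch}{1.2}
     \begin{array}{c|cccc}
       (s,t) & (0,0)      & (1,0)   & (0,1)   & (1,1) \\ \hline
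       f     & 1 + \delta & 1 + a_1 & 1 + a_2 & 1
     \end{array}
  \]
  is $k$-singular.
\end{Lemma}

\begin{proof}
  The set $Z(f)$ is the union of
  \begin{equation} \label{E:Zi}
    \begin{aligned}
      Z_0 &= \{s = 0,\ t = 0,\ x = 0\} \,, \\
      Z_1 &= \{s = 1,\ t = 0,\ a_1 = 1\} \,, \\
      Z_2 &= \{s = 0,\ t = 1,\ a_2 = 1\} \,.
    \end{aligned}
  \end{equation}
  Since $a_1$ and~$a_2$ vanish when $x = 0$, we have $\delta = 0$ on $Z_1 \cup Z_2$.
  We write $\CI = \CI_k(f)$ and $\CM = \CM_k(f)$, and we set
  \begin{equation} \label{E:b}
    b_1 = 1 + a_1 + (1 + s) r \qquad\text{and}\qquad b_2 = 1 + a_2 + (1 + t) r \,.
  \end{equation}
  We claim that
  \begin{equation} \label{E:identity}
    f = s b_1 + t b_2 + (1 + s + t)(1 + \delta) + s t r \,.
  \end{equation}
  For $(s,t) = (0,0)$, $(1,0)$ and~$(0,1)$, the right hand side is $1 + \delta$, $1 + a_1$
  and $1 + a_2$, respectively. For $(s,t) = (1,1)$, it is
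  $(1 + a_1) + (1 + a_2) + (1 + \delta) + r = 1$. So~\eqref{E:identity} holds, and it
  remains to show that each of its terms is in~$\CM$.
  \begin{enumerate}[(1)]
    \item The function~$b_1$ has degree at most~$k$. On~$Z_0$ we have $a_1 = 0$ and
          $r = 1$, so $b_1 = 0$. On~$Z_1$ we have $a_1 = 1$ and $s = 1$, so $b_1 = 0$.
          On~$Z_2$ we have $s = 0$ and $r = a_1 + 1$, so again $b_1 = 0$.
          Hence $b_1 \in \CI$, and $b_2 \in \CI$ by symmetry. This shows that
          $s b_1 + t b_2 \in \CM$.
    \item The function $1 + \delta$ is the sum of the monomials $x_I = \prod_{i \in I} x_i$
          over the nonempty subsets $I \subseteq \{1, \ldots, k\}$. Given~$I$, pick
          $i \in I$. Set $I' = I \setminus \{i\}$ if $\#I \ge 2$, and $I' = I$ otherwise.
          Then $x_I = x_i x_{I'}$ and $1 \le \#I' \le k - 1$. The function
          $(1 + s + t) x_{I'}$ has degree at most~$k$. It vanishes on~$Z_0$ because
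          $x_{I'}$ does, and on $Z_1 \cup Z_2$ because $1 + s + t$ does. So it is
          in~$\CI$, and $(1 + s + t) x_I \in \CM$.
    \item The function $st$ vanishes on~$Z(f)$. Let $\mu$ be a monomial of~$r$.
          If $\mu = 1$, then $s t \mu = s \cdot st \in \CM$. Otherwise $\mu = \xi \mu'$
          with a coordinate~$\xi$ and $\deg \mu' \le k - 2$. Then $s t \mu' \in \CI$, and
          so $s t \mu \in \CM$. \qedhere
  \end{enumerate}
\end{proof}

%==========================================================================

\section{Proof of Theorem~\ref{ThmMod4}} \label{S:mod4}

Let $d \ge 5$ be odd. We construct a function~$P$ as in Proposition~\ref{P:criterion}
with $n = 2d$. The coordinates on~$\{0,1\}^{2d}$ are
\[ s, \quad t, \quad x = (x_1, \ldots, x_{d-2}), \quad y = (y_1, \ldots, y_d) \,. \]
We abbreviate
\[ A = x_3 \cdots x_{d-2} \qquad\text{and}\qquad Y = y_5 \cdots y_d \,. \]
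Each of these products has $d - 4 \ge 1$ factors; for $d = 5$ we simply have $A = x_3$ and
$Y = y_5$. We consider the following functions with values in $\{0,1\} \subseteq \Z/4\Z$:
\begin{align*}
  \delta &= (1 - x_1) \cdots (1 - x_{d-2}) \,, \\
  m_1 &= A y_1 y_2 \,, & m_2 &= x_1 y_3 Y \,, \\
  m_3 &= A x_2 y_4 \,, & m_4 &= (1 - A) \, x_2 \, (y_4 - x_1)^2 \,.
\end{align*}
We set
\[ c_1 = m_1 + m_2 + m_4 \qquad\text{and}\qquad c_2 = m_1 + m_2 + m_3 \,. \]

\begin{Lemma} \label{L:c}
  The functions $c_1$ and~$c_2$ have degree at most $d - 1$ and vanish when $x = 0$.
  Their reductions $\bar{c}_1$ and~$\bar{c}_2$ have degree at most $d - 2$, and
  $r = \bar{\delta} + \bar{c}_1 + \bar{c}_2$ has degree at most $d - 3$.
\end{Lemma}

\begin{proof}
  Each~$m_i$ has one of the~$x_j$ as a factor. The functions $m_1$, $m_2$ and~$m_3$ have
  degree $d - 2$. Since $(y_4 - x_1)^2 = y_4 + x_1 - 2 x_1 y_4$, we have
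  $\deg m_4 \le d - 1$, and $\bar{m}_4 = (1 + A) x_2 (y_4 + x_1)$ has degree $d - 2$. Finally,
  \[ \bar{c}_1 + \bar{c}_2 = \bar{m}_3 + \bar{m}_4 = x_1 x_2 A + x_2 (y_4 + x_1) \,. \]
  Here $x_1 x_2 A = x_1 \cdots x_{d-2}$ cancels the only monomial of degree $d - 2$
  in~$\bar{\delta}$, and the other term has degree $2 \le d - 3$.
\end{proof}

Modulo~$2$, our function~$P$ will be the one that Lemma~\ref{L:glue} associates to
$\bar{c}_1$ and~$\bar{c}_2$. On each of the three parts of its zero set, we need
a correction term that removes the nontrivial zeros modulo~$4$. These terms are the
$\F_2$-valued functions
\begin{equation} \label{E:eta}
  \begin{aligned}
    \eta_0 &= 1 + (1 + y_1) \cdots (1 + y_d) + x_1 y_1 y_2 y_3 Y \,, \\
    \eta_1 &= (1 + y_1)(1 + y_3)(1 + y_4 + x_1) \, y_2 Y \,, \\
    \eta_2 &= (1 + y_1)(1 + y_3)(1 + y_4) \, y_2 Y + y_1 y_2 \, (1 + A + x_1 y_3 Y) \,.
  \end{aligned}
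\end{equation}
Each of them has degree~$d$. The essential point is that they all have the same part of
degree~$d$, namely $y_1 y_2 y_3 (y_4 + x_1) Y$. Therefore
\begin{equation} \label{E:top}
  \deg(\eta_1 - \eta_0) \le d - 1 \qquad\text{and}\qquad \deg(\eta_2 - \eta_0) \le d - 1 \,.
\end{equation}
We define three $\Z/4\Z$-valued functions of~$(x, y)$ by
\[ P_0 = 1 - \delta + 2 \eta_0 \,, \qquad
   P_1 = 1 + c_1 + 2 \eta_1 \,, \qquad
   P_2 = 1 + c_2 + 2 \eta_2 \,.
\]

\begin{Lemma} \label{L:nozeros}
  The only zero of~$P_0$ is $(x,y) = 0$. The functions $P_1$ and~$P_2$ have no zeros.
\end{Lemma}

\begin{proof}
  If $x \neq 0$, then $P_0$ is odd. If $x = 0$, then $P_0 = 2\eta_0$ and
  $\eta_0 = 1 + \prod_i (1 + y_i)$, which vanishes only for $y = 0$.

  Next we consider~$P_1$. If $c_1$ is even, then $P_1$ is odd. So assume that $c_1$ is odd.
  We have $m_1 m_4 = 0$, since $A (1 - A) = 0$. Hence exactly one of $m_1$, $m_2$, $m_4$ is
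  equal to~$1$, and $c_1 = 1$. According to which one it is, we have $y_1 = 1$ or $y_3 = 1$
  or $y_4 \neq x_1$. In each case $\eta_1 = 0$, so $P_1 = 2$.

  Finally we consider~$P_2$, where we can again assume that $c_2$ is odd. Then either
  exactly one of $m_1$, $m_2$, $m_3$ is equal to~$1$, or all three are. In particular, at
  least one of $y_1$, $y_3$, $y_4$ equals~$1$, so the first summand of~$\eta_2$ vanishes.
  Using $y_1 y_2 A = y_1 y_2 \bar{m}_1$ and $\bar{m}_1 + \bar{m}_2 + \bar{m}_3 = 1$,
  we obtain
  \[ \eta_2 = y_1 y_2 \, (1 + \bar{m}_1 + \bar{m}_2) = y_1 y_2 \, \bar{m}_3
            = \bar{m}_1 \bar{m}_3 \,;
  \]
  the last equality holds because $A \bar{m}_3 = \bar{m}_3$. If exactly one of the three
  equals~$1$, then $\eta_2 = 0$ and $P_2 = 1 + 1 = 2$. If all three equal~$1$, then
  $\eta_2 = 1$ and $P_2 = 1 + 3 + 2 = 2$ in~$\Z/4\Z$.
\end{proof}

Let $\tilde{r}$ be a $\Z/4\Z$-valued lift of~$r$ of degree at most $d - 3$, and set
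\begin{equation} \label{E:P}
  P = P_0 + s \, (P_1 - P_0) + t \, (P_2 - P_0) + s t \, \tilde{r} \,.
\end{equation}
We check the three conditions in Proposition~\ref{P:criterion}.

We have $\deg P_0 \le d$. For $i = 1, 2$, the difference
$P_i - P_0 = \delta + c_i + 2 (\eta_i - \eta_0)$ has degree at most $d - 1$ by
Lemma~\ref{L:c} and~\eqref{E:top}. So $\deg P \le d$, which is condition~\eqref{I:degree}.

For $(s,t) = (0,0)$, $(1,0)$ and~$(0,1)$, the function~$P$ restricts to $P_0$, $P_1$
and~$P_2$, respectively. For $(s,t) = (1,1)$, we find that
\[ \bar{P} = (1 + \bar{\delta}) + (1 + \bar{c}_1) + (1 + \bar{c}_2) + r = 1 \,, \]
so $P$ is odd there. Together with Lemma~\ref{L:nozeros}, this gives
condition~\eqref{I:zeros}.

The same computation shows that $\bar{P}$ is the function~$f$ of Lemma~\ref{L:glue} with
$k = d - 2$, $a_1 = \bar{c}_1$ and $a_2 = \bar{c}_2$. The assumptions of that lemma hold by
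Lemma~\ref{L:c}. So $\bar{P}$ is $(d-2)$-singular, which is condition~\eqref{I:singular}.

Proposition~\ref{P:criterion} now gives a form of degree~$d$ in $2d + 1$ variables that is
anisotropic modulo~$4$. This proves Theorem~\ref{ThmMod4}. \qed

%==========================================================================

\section{Proof of Theorem~\ref{ThmMain}} \label{S:main}

Let $d \ge 5$ be odd. We apply Lemma~\ref{L:stack} to the form provided by
Theorem~\ref{ThmMod4}. The result is a form~$F$ of degree~$d$ with integral coefficients in
\[ (2d + 1) \, \frac{d-1}{2} + d = d^2 + \frac{d-1}{2} \]
variables that is anisotropic modulo~$2^d$, and hence over~$\Q_2$. This proves
Theorem~\ref{ThmMain}. \qed

\begin{proof}[Proof of Corollary~\ref{CorDegrees}]
  For $d \le 3$ and every~$p$, each form of degree~$d$ over~$\Q_p$ in more than
  $d^2$~variables has a nontrivial zero; see \cite[Ch.~IV]{Serre} for $d = 2$
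  and~\cite{Lewis} for $d = 3$. For $d \ge 4$, a counterexample over~$\Q_2$ is given by
  Proposition~\ref{P:even} or by Theorem~\ref{ThmMain}, according to the parity of~$d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorSmooth}]
  Every form congruent to~$F$ modulo~$2^d$ is again anisotropic modulo~$2^d$. These forms
  are Zariski dense in the space of all forms of the given degree and number of variables.
  So one of them lies in the nonempty open subset of nonsingular forms.
\end{proof}

%==========================================================================

\section{An explicit quintic form} \label{S:quintic}

We now carry out the construction for $d = 5$, so that the result can also be checked
independently by evaluating one form on $(\Z/4\Z)^{11}$.

Let $g$ be a multilinear polynomial over~$\Z$ of degree at most~$3$ without constant term.
We write $g^\sharp$ for the quartic form obtained from~$g$ by the following replacements of
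monomials, where $a$, $b$, $c$ denote distinct variables:
\[ a \mapsto a^4 \,, \qquad ab \mapsto a^2 b^2 \,, \qquad abc \mapsto -abc \, (a + b + c) \,. \]
By~\eqref{E:indicator}, we have $g^\sharp(z) \equiv g([z]) \bmod 4$.
For a multilinear polynomial~$h$ over~$\F_2$ of degree at most~$m$ without constant term,
we write $h^{[m]}$ for a form of degree~$m$ obtained as in the proof of Lemma~\ref{L:mod2}.

\begin{Example} \label{Ex:quintic}
  The variables are $u, s, t, x_1, x_2, x_3, y_1, \ldots, y_5$. We define the following
  polynomials over~$\Z$:
  \begin{align*}
    \gamma_1 &= x_3 y_1 y_2 + x_1 y_3 y_5 + (1 - x_3) x_2 (y_4 + x_1) \,, \\
    \gamma_2 &= x_3 y_1 y_2 + x_1 y_3 y_5 + x_2 x_3 y_4 \,, \\
    q   &= x_1 + x_2 + x_3 + x_1 x_3 + x_2 x_3 + x_2 y_4 \,, \\[4pt]
    g_s &= s + \gamma_1 + (1 - s) q + s t \,, \\
    g_t &= t + \gamma_2 + (1 - t) q \,, \\
    g_1 &= (1 - s - t)(x_1 + x_2 + x_3 + x_2 x_3) + s t (1 + x_3) \,, \\
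    g_2 &= (1 - s - t)(x_2 + x_3) + s t (1 + x_3 + y_4) \,, \\
    g_3 &= (1 - s - t) x_3 + s t \,.
  \end{align*}
  Let $\delta = (1 + x_1)(1 + x_2)(1 + x_3)$, and let $\eta_0$, $\eta_1$, $\eta_2$ be given
  by~\eqref{E:eta} with $A = x_3$ and $Y = y_5$. We define the following polynomials
  over~$\F_2$:
  \begin{align*}
    f &= 1 + \delta + s (\delta + \gamma_1) + t (\delta + \gamma_2) + s t (1 + q) \,, \\
    h &= \eta_0 + s \bigl(\eta_0 + \eta_1 + (1 + x_3) x_1 x_2 y_4\bigr) + t (\eta_0 + \eta_2) \,.
  \end{align*}
  Then $\deg f \le 4$ and $\deg h \le 5$, and the quintic form
  \[ \Phi = u^5 + u f^{[4]} + s g_s^\sharp + t g_t^\sharp
              + x_1 g_1^\sharp + x_2 g_2^\sharp + x_3 g_3^\sharp + 2 h^{[5]}
  \]
  in eleven variables is anisotropic modulo~$4$.

  To see this, it suffices to verify \eqref{E:decomp} and~\eqref{E:correction} for the
  function~$P$ of~\eqref{E:P}. Modulo~$2$, we have $\gamma_i = \bar{c}_i$, $1 + q = r$ and
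  $f = \bar{P}$. In the notation of~\eqref{E:b}, $\bar{g}_s = b_1 + st$ and $\bar{g}_t = b_2$,
  so both vanish on~$Z(f)$. The polynomials $g_1$, $g_2$, $g_3$ vanish on~$Z(f)$ even
  over~$\Z$, and as functions modulo~$2$,
  \[ x_1 g_1 + x_2 g_2 + x_3 g_3 = (1 + s + t)(1 + \delta) + s t q \,. \]
  So~\eqref{E:decomp} follows from~\eqref{E:identity}. On the sets $Z_0$, $Z_1$, $Z_2$
  of~\eqref{E:Zi}, the sum $s g_s + t g_t + \sum_i x_i g_i$ is equal to
  \[ 0 \,, \qquad 1 + \gamma_1 = 1 + c_1 + 2 (1 - x_3) x_1 x_2 y_4 \,, \qquad
     1 + \gamma_2 = 1 + c_2 \,,
  \]
  respectively. Adding $2h$ gives $P_0$, $P_1$ and~$P_2$ on these sets, which
  is~\eqref{E:correction}.

  Now let $N$ be a quintic form in five variables that is anisotropic modulo~$2$, for example
  the norm form of the unramified quintic extension of~$\Q_2$ with respect to an integral
  basis. Then
  \[ \Phi(X) + 4 \, \Phi(X') + 16 \, N(W) \]
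  is a quintic form in $11 + 11 + 5 = 27$ variables that is anisotropic over~$\Q_2$.
\end{Example}

%==========================================================================

\section{Odd primes} \label{S:odd}

By Dumke's theorem~\cite{Dumke}, every quintic form in $26$~variables over~$\Q_p$ has a
nontrivial zero when $p \ge 11$. Example~\ref{Ex:quintic} shows that this is false for
$p = 2$. Three primes remain.

\begin{Question}
  Does Artin's conjecture hold for quintic forms over $\Q_3$, $\Q_5$ and~$\Q_7$?
\end{Question}

Our construction does not carry over to these primes directly. It uses quartic forms whose
value modulo~$p^2$ depends only on the argument modulo~$p$. If a form~$G$ of degree~$m$ has
this property and $G(z)$ is a unit, then comparing $G(z)$ with
\[ G\bigl((1 + p) z\bigr) \equiv (1 + mp) \, G(z) \bmod p^2 \]
shows that $p$ divides~$m$. For $m = 4$, this leaves only $p = 2$.

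We also make no claim that the number of variables in Theorem~\ref{ThmMain} is maximal.
In particular, we do not know whether there is an anisotropic quintic form over~$\Q_2$ in
$28$~variables.

%==========================================================================

\end{document}
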